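\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}

\title[Almost sure global well-posedness for the 4D NLS]{Almost sure global well-posedness for the energy-critical NLS on $\T^4$ below the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing cubic NLS on the four-dimensional torus is almost surely globally well-posed for Gaussian data with covariance $(1-\Delta)^{-s}$, $\frac83<s\le3$. These data have infinite energy and are supercritical for the scaling, and only local solutions were known. The proof rests on a form of quantitative quasi-invariance in which the solution is observed at finite resolution.
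\end{abstract}

\maketitle

\section{Introduction}

\subsection{The energy-critical NLS on the torus}
The subject of this paper is the Cauchy problem
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=|u|^2u,\qquad u|_{t=0}=u_0,\qquad (t,x)\in\R\times\T^4,
\end{equation}
where $\T^4=(\R/2\pi\Z)^4$ carries the normalized Lebesgue measure. Its conserved quantities include
\[
M[u]=\int_{\T^4}|u|^2,\qquad H[u]=\frac12\int_{\T^4}|\nabla u|^2+\frac14\int_{\T^4}|u|^4,
\]
and the energy space $H^1$ is critical for the scaling. Following Herr--Tataru--Tzvetkov \cite{HTT1,HTT2} and Ionescu--Pausader \cite{IP}, Yue solved the problem for data of finite energy. Below, $X^1(I)\subset C(I;H^1)$ is the atomic space of \cite{HTT1}.

\begin{thm}[{\cite[Theorems 1.1 and 7.2, with Section 4]{Y1}}]\label{Yue}
For $u_0\in H^1(\T^4)$, equation \eqref{NLS} has a unique global solution $u\in X^1_{\rm loc}(\R)$. It conserves $M$ and $H$. If $\|u_0\|_{H^1}\le\Gamma$, then $\|u\|_{X^1([0,1])}\le C(\Gamma)$.
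\end{thm}

Below the critical regularity one turns to random data. Nahmod--Staffilani \cite{NS} constructed local solutions below $H^1$ for the energy-critical equation on $\T^3$. Yue \cite{Y2} treated the cubic equation on $\T^d$, $d\geq3$, which includes \eqref{NLS}, and Luo \cite{Luo} recently covered non-algebraic powers in every dimension. See also the general theory of Deng--Nahmod--Yue \cite{DNY2}. None of these works gives global solutions.

The usual ways to globalize do not apply to \eqref{NLS}. Bourgain's argument \cite{Bo,DNY1} needs an invariant measure. For wave equations one can estimate the energy of the nonlinear part directly \cite{BT,Po}, but for NLS this estimate loses a derivative. On $\R^4$ the loss is recovered, for randomized radial data, by local smoothing and Morawetz estimates \cite{KMV,DLM}, which depend on waves escaping to infinity. On the circle there are global results without invariance \cite{CO,FT}, at regularities above the scaling.

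\subsection{Global solutions for random initial data}
Let $(g_k)_{k\in\Z^4}$ be independent standard complex Gaussians, and let $\mu_s$ be the law of
\begin{equation}\label{data}
\phi(x)=\sum_{k\in\Z^4}\frac{g_k}{\la k\ra^s}e^{ik\cdot x},\qquad \la k\ra=(1+|k|^2)^{1/2}.
\end{equation}
Almost surely, $\phi\in H^\sigma$ if and only if $\sigma<s-2$. Thus $\phi$ has infinite energy exactly when $s\le3$. Let $\pi_n$ be the projection on the frequencies $|k|\le n$.

\begin{thm}\label{main}
Let $\frac83<s\le3$ and $f\in H^1(\T^4)$. Put $u_0=f+\phi$ and $m=M[u_0]$. For $\mu_s$-almost every $\phi$, equation \eqref{NLS} has a global solution of the form
\begin{equation}\label{structure}
u(t)=e^{it(\Delta-2m)}\phi+w(t),\qquad w\in X^1_{\rm loc}(\R)\subset C(\R;H^1).
\end{equation}
It is the only solution of this form on any interval containing $0$. For all $T\ge1$ and $\sigma<s-2$, the solutions with data $\pi_nu_0$ converge to $u$ in $C([-T,T];H^\sigma\cap L^4)$. Moreover, with $C_0=2/(s-\frac83)$,
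\begin{equation}\label{growth}
\E\sup_{|t|\le T}\big(\|u(t)\|_{H^\sigma}^2+\|u(t)\|_{L^4}^4\big)\le C(s,\sigma,\|f\|_{H^1})\,T^{C_0}.
\end{equation}
\end{thm}

\begin{rem}
The data may lie almost $\frac13$ of a derivative below the critical space, and no smallness is assumed. We know of no earlier almost sure global result for a periodic NLS with scaling-supercritical Gaussian data that does not use an invariant measure. We do not claim that $\frac83$ is optimal, and the proof does not cover the quintic equation on $\T^3$.
\end{rem}

\subsection{Quantitative quasi-invariance at finite resolution}
Our starting point is an idea of Sun--Tzvetkov \cite{ST}, which belongs to the program begun in \cite{Tz}; see also \cite{FT}. On $\T^2$, they use a normal form and an energy cutoff to compare the law of $u(t)$ quantitatively with the initial Gaussian law. This comparison then replaces invariance in Bourgain's iteration of the local theory.

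Two obstacles arise for \eqref{NLS}. The energy is infinite. Also, quasi-invariance is not to be expected in dimension four, where Coe \cite{Coe} has found that Gaussian measures evolve singularly. We therefore compare the two laws only after adding noise. Fix a smooth radial function $0\le\chi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For real $N\ge4$, define the Fourier multiplier and the noise
\begin{equation}\label{channel}
A_N(k)=N^s\Big(1+\frac{\la k\ra^2}{N^2}\Big)^{-1}\chi\Big(\frac{k}{N^2}\Big),\qquad \xi=\sum_{|k|\le2N^2}\xi_ke^{ik\cdot x}.
\end{equation}
The $\xi_k$ are standard complex Gaussians, independent of each other and of $\phi$. In $A_N\phi+\xi$ the signal dominates for $|k|\ll N$ and the noise dominates for $|k|\gg N$. We write $\Ent(X\,|\,X')$ for the relative entropy of the law of $X$ with respect to that of $X'$.

\begin{thm}\label{entropy}
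The solution of Theorem \ref{main} satisfies, for all $t\in\R$,
\[
\int_4^\infty N^{2-2s}\,\Ent\big(A_Nu(t)+\xi\,\big|\,A_N\phi+\xi\big)\frac{dN}{N}\le C(s,\|f\|_{H^1})\la t\ra^{C_0}.
\]
\end{thm}

Each relative entropy is the sum of a quadratic term and a loss of mutual information. The weight $N^{2-2s}$ makes the quadratic terms add up to the increment of the kinetic energy, which the conservation laws bound from above. The loss of information measures the failure of Liouville's theorem at resolution $N$. Its rate is the growth rate of the distance between two solutions compatible with the same observation. Two such solutions are close in $L^\infty$ at frequency $N$, even where they concentrate, and this allows a normal form argument to close.

\begin{rem}
Combining energy and entropy in this way is in the spirit of the energy--Casimir method, in particular of the relative free energy used by Lewin--Sabin \cite{LS} for the Hartree equation. The derivative formula in Lemma \ref{info} is a variant of the identity of Guo--Shamai--Verd\'u \cite{GSV}, written with two samples from the posterior as is customary in Bayesian inference \cite{ZK}. Passing from an a priori bound to global existence by perturbing the critical theory is the strategy of \cite{Po,BOP}.
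\end{rem}

\section{The free energy and the a priori bound}\label{sec:free}

\subsection{Notation and the size functional}
Fix $\frac83<s\le3$, $f\in H^1$ and $\frac23<\sigma_0<s-2$. Implicit constants may depend on $s$, $\sigma_0$ and $\|f\|_{H^1}$. We write $a\lessapprox b$ if $a\le C_\varepsilon N^\varepsilon b$ for every $\varepsilon>0$. Put
\[
F(u)=|u|^2u,\qquad \cL=i\partial_t+\Delta,\qquad \la u,v\ra=\int u\bar v,\qquad \|\cdot\|_p=\|\cdot\|_{L^p(\T^4)}.
\]
The letters $J,K,L$ denote powers of $2$. Let $P_{\le K}$ have symbol $\chi(k/K)$ if $K\ge1$, and let $P_{\le K}=0$ if $K<1$. Set $P_K=P_{\le K}-P_{\le K/2}$ and $u_K=P_Ku$.

Let $\Pi_K$ and $\Pi_K^0$ be the projections on $|k|\le K^{3/4}$ and on $0<|k|\le K^{3/4}$, and put
\[
\mathcal Q_K(z,v)=\|\Pi^0_K(\bar zv)\|_{L^2_{t,x}}+\|\Pi_K(zv)\|_{L^2_{t,x}}.
\]
The properties of Gaussian data that we need are recorded by the norm
\[
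\|\psi\|_Z=\sup_{K\ge1}\Big(K^{\sigma_0}\|e^{it\Delta}\psi_K\|_{L^\infty_{t,x}}+K^{7/6}\sup_{\|h\|_2\le1}\mathcal Q_K(e^{it\Delta}\psi_K,e^{it\Delta}h)\Big),
\]
where $t\in\R/2\pi\Z$. This norm is invariant under $e^{it\Delta}$, and $Z\subset L^\infty\cap H^\sigma$ for $\sigma<\sigma_0$. We measure solutions by
\[
\cE(u)=1+\|u\|_4^4+\inf_{u=\psi+V}\big(\|\psi\|_Z^{12}+\|V\|_{H^1}^2\big).
\]
This functional is continuous on $Z+H^1$.

\subsection{The free energy}
For a random function $U$, let $\cI_N(U)$ be the mutual information between $A_NU$ and $A_NU+\xi$. The facts about it that we use are proved in Appendix \ref{app}.

We approximate $\phi$ by trigonometric polynomials, chosen so that the energy matches the entropies exactly. Define
\[
\omega_n(k,\gamma)=\int_4^n\frac{A_N(k)^2}{1+\gamma A_N(k)^2}N^{1-2s}\,dN,\qquad \omega(k)=\omega_\infty(k,\la k\ra^{-2s})>0.
\]
If we omit $\chi$ and integrate over $(0,\infty)$, the substitution $N=\la k\ra x$ turns $\omega(k)$ into $c_s\la k\ra^2$, with $0<c_s<\infty$. These changes only affect $N\le\max(4,|k|^{1/2})$, and the integrand is always at most $N^5\la k\ra^{-4}$. Hence
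\begin{equation}\label{omega}
\omega(k)=c_s\la k\ra^2+O(1),\qquad \omega(k)\sim\la k\ra^2,\qquad \omega_n(k,0)\le n^6\la k\ra^{-4}.
\end{equation}
Fix a dyadic $C_1\geq1$ such that $\omega_n(k,0)\le\frac12\omega(k)$ whenever $\la k\ra\ge C_1n$. From now on $n\ge8C_1$ is dyadic. Let $\gamma_{n,k}$ be the least $\gamma\ge0$ with $\omega_n(k,\gamma)\le\omega(k)$. Since $\omega_\infty(k,\cdot)$ is strictly decreasing, we have:
\begin{itemize}
\item $\gamma_{n,k}\le\la k\ra^{-2s}$, and $\gamma_{n,k}\to\la k\ra^{-2s}$ as $n\to\infty$;
\item $\gamma_{n,k}=0$ if $\la k\ra\ge C_1n$, and $\omega_n(k,\gamma_{n,k})=\omega(k)$ if $\gamma_{n,k}>0$.
\end{itemize}
Put $\phi_n=\sum_k\sqrt{\gamma_{n,k}}\,g_ke^{ik\cdot x}$. For a random function $U$ with $\E\|U\|_{H^1}^4<\infty$, let
\[
D_N(U)=\Ent(A_NU+\xi\,|\,A_N\phi_n+\xi).
\]
By Lemma \ref{info}(b),
\begin{equation}\label{DN}
D_N(U)=\sum_k\frac{A_N(k)^2}{1+\gamma_{n,k}A_N(k)^2}\big(\E|\widehat U(k)|^2-\gamma_{n,k}\big)+\cI_N(\phi_n)-\cI_N(U).
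\end{equation}
The free energy is
\[
\mathcal F_n(U)=\int_4^nD_N(U)N^{1-2s}\,dN+\E\|U\|_4^4+\sum_{\la k\ra\ge C_1n}\la k\ra^2\,\E|\widehat U(k)|^2.
\]

Let $u_n$ be the solution with data $f+\phi_n$ given by Theorem \ref{Yue}. Fix $T\ge1$ and put $\cE_*=\sup_{[0,T]}\cE(u_n(t))$. For each $n$, the conservation laws give $\E\cE_*<\infty$. In the next three statements $t_*$ is any random variable with values in $[0,T]$, and the constants do not depend on $n$, $T$ or $t_*$.

\begin{lem}\label{balance}
We have
\[
\mathcal F_n(u_n(t_*))\lesssim1+\int_4^n\big(\cI_N(u_n(0))-\cI_N(u_n(t_*))\big)_+N^{1-2s}\,dN.
\]
\end{lem}

\begin{proof}
Let $U=u_n(t_*)$. Translation by $f$ does not change the information, so $\cI_N(\phi_n)=\cI_N(u_n(0))$. Integrate \eqref{DN} against $N^{1-2s}dN$. By the properties of $\gamma_{n,k}$, the sum over $k$ contributes at most
\[
\sum_k\omega(k)\big(\E|\widehat U(k)|^2-\gamma_{n,k}\big)-\frac12\sum_{\la k\ra\ge C_1n}\omega(k)\,\E|\widehat U(k)|^2.
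\]
By \eqref{omega} and conservation of mass, the first sum is $c_s(\E\|U\|_{H^1}^2-\E\|\phi_n\|_{H^1}^2)+O(1)$. Since $\phi_n$ is centered, conservation of $M+2H$ gives
\[
\E\|U\|_{H^1}^2-\E\|\phi_n\|_{H^1}^2=\|f\|_{H^1}^2+\tfrac12\E\|f+\phi_n\|_4^4-\tfrac12\E\|U\|_4^4\le C-\tfrac12\E\|U\|_4^4.\qedhere
\]
\end{proof}

\begin{prop}[Coercivity]\label{coercive}
We have $\E\,\cE(U)\lesssim1+\mathcal F_n(U)$ for every $U$ as above.
\end{prop}

\begin{prop}[Loss of information]\label{loss}
For every $N\ge4$,
\[
N^{2-2s}\big(\cI_N(u_n(0))-\cI_N(u_n(t_*))\big)\lessapprox TN^{\frac83-s}\,\E\min(\cE_*,N^{2/3}).
\]
\end{prop}

Proposition \ref{coercive} is proved in Section \ref{sec:coercive}, and Proposition \ref{loss} in Sections \ref{sec:two} and \ref{sec:loss}.

\subsection{The a priori bound}
\begin{cor}\label{apriori}
Uniformly in $n$ and $T\ge1$,
\[
\E\sup_{0\le t\le T}\cE(u_n(t))+\sup_{0\le t\le T}\mathcal F_n(u_n(t))\lesssim T^{C_0}.
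\]
\end{cor}

\begin{proof}
Let $\delta=1/C_0$, so that $\frac83-s=-2\delta$. We have $\min(\cE_*,N^{2/3})\le\cE_*^{1-\delta}N^{2\delta/3}$. The three statements above and Jensen's inequality give
\[
\E\,\cE(u_n(t_*))\lesssim1+\mathcal F_n(u_n(t_*))\lesssim T(\E\cE_*)^{1-\delta}.
\]
Take for $t_*$ the first time at which $\cE(u_n(t))=\cE_*$. Since $\E\cE_*$ is finite, we obtain $\E\cE_*\lesssim T^{1/\delta}$. Then take $t_*$ constant.
\end{proof}

\section{Gaussian estimates and coercivity}\label{sec:coercive}

\begin{lem}\label{gauss}
There is $\eta>0$ with the following property. If $G=\sum_{K\le\la k\ra<2K}c_kg_ke^{ik\cdot x}$ with $|c_k|\le aK^{-s}$, then $(\E\|G\|_Z^p)^{1/p}\lesssim_paK^{-\eta}$ for all $p<\infty$.
\end{lem}

\begin{proof}
Only $O(1)$ blocks $K'\sim K$ enter the norm. The function $z=e^{it\Delta}P_{K'}G$ is a trigonometric polynomial in $(t,x)$ of degree $O(K^2)$, with pointwise variance $O(a^2K^{4-2s})$. Bernstein's inequality from $L^q$ to $L^\infty$, with $q$ large, gives
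\begin{equation}\label{sup}
(\E\|z\|_{L^\infty_{t,x}}^p)^{1/p}\lesssim_{p,\varepsilon}aK^{2-s+\varepsilon}.
\end{equation}

For the second part of the norm we use \cite[Theorem 1.5]{Tr}. It states that a series $\sum\mathsf g_kM_k$ of $d_1\times d_2$ matrices, with independent standard real Gaussian coefficients, has norm at least $r$ with probability at most $(d_1+d_2)e^{-r^2/2v}$. Here $v=\max(\|\sum M_k^*M_k\|,\|\sum M_kM_k^*\|)$.

In the Fourier bases, the map $h\mapsto\Pi^0_{K'}(\bar ze^{it\Delta}h)$ is a Gaussian series with coefficients of size $O(aK^{-s})$. Its $k$-th matrix $M_k$ sends the mode $k'$ to the space-time mode
\[
(j,\tau)=(k'-k,\ |k|^2-|k'|^2)
\]
if $0<|j|\le K'^{3/4}$, and to zero otherwise. Both $\sum M_k^*M_k$ and $\sum M_kM_k^*$ are diagonal. The entries of the first are bounded by the number of admissible $j$, which is $O(K^3)$. The entries of the second count the $|k|\lesssim K$ with $|k|^2-|k+j|^2=\tau$. Since $j\ne0$, there are $O(K^3)$ of these.

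For $h\mapsto\Pi_{K'}(ze^{it\Delta}h)$, the last equation becomes $|k|^2+|j-k|^2=-\tau$. It has $O(K^3)$ solutions for every $j$. All dimensions are polynomial in $K$. Splitting $g_k$ into real and imaginary parts, we find that both operator norms have all moments $O(aK^{\frac32-s+\varepsilon})$. The lemma follows because $\sigma_0+2<s$ and $\frac76+\frac32<s$.
\end{proof}

Summing over $K$ shows that $\phi\in Z$ almost surely, and that $\E\|\phi_n-\phi\|_Z^2\to0$ by dominated convergence. It also gives $\E\|\phi-\pi_j\phi\|_Z^p\lesssim_pj^{-\eta p}$ for all integers $j\geq1$. Hence $\pi_j\phi\to\phi$ in $Z$ almost surely.

\begin{proof}[Proof of Proposition \ref{coercive}]
For $1\le K<C_1n$, let $Q_K$ be the projection on $K\le\la k\ra<2K$, and let $K^*=\min(\max(K,4),n/2)$. By averaging, we can choose $N_K\in[K^*,2K^*]$ so that
\[
\sum_KK^{2-2s}D_{N_K}(U)\lesssim\mathcal F_n(U).
\]
Fix $K$ and write $A=A_{N_K}$. On the range of $Q_K$ we have $A(k)\sim K^s$ and $1+\gamma_{n,k}A(k)^2\sim1$.

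Talagrand's inequality \cite{Ta} bounds the squared quadratic Wasserstein distance to the standard real Gaussian measure by twice the relative entropy. After rescaling the coordinates, it provides a coupling of $X=AU+\xi$ with a copy $G$ of $A\phi_n+\xi$ such that
\[
\E\|Q_K(X-G)\|_2^2\lesssim D_{N_K}(U).
\]
Realize $U$, $X$ and $G$ on one probability space, and define the following functions of $U$:
\[
\psi^K=\E[A^{-1}Q_KG\,|\,U],\qquad V^K=\E[A^{-1}Q_K(X-G)\,|\,U].
\]
Then $Q_KU=\psi^K+V^K$. Jensen's inequality and Lemma \ref{gauss} give
\[
(\E\|\psi^K\|_Z^{12})^{1/12}\lesssim K^{-\eta},\qquad \E\|V^K\|_{H^1}^2\lesssim K^{2-2s}D_{N_K}(U).
\]
Set $\psi=\sum\psi^K$ and $V=U-\psi$. Then $\E\|\psi\|_Z^{12}\lesssim1$. The function $V$ is the orthogonal sum of the $V^K$ and of the part of $U$ with $\la k\ra\ge C_1n$. Hence $\E\|V\|_{H^1}^2\lesssim\mathcal F_n(U)$.
\end{proof}

\section{Modified energy estimate I: Two solutions}\label{sec:two}

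This section is deterministic. Fix $N\ge4$ and a dyadic number $1\le R\le N^{1/6}$. Write $A=A_N$.

\subsection{The normal form}
For each $K$, put $L_K=2^{-10}K/R$ and $\ell_K=P_{\le L_K}u$. Thus $\ell_K=0$ unless $K\ge2^{10}R$. Define
\[
\mathcal B(u)=\frac12\sum_{2\le K\le N^3}\ell_K^2\,q_K,\qquad q_K=(-\Delta)^{-1}\bar u_K,
\]
and, for $0\le\theta\le1$,
\[
\Psi_\theta(u)=\tfrac1{\sqrt2}\big(Au,\ A(u+2\theta\mathcal B(u))\big).
\]
Keeping $Au$ as a separate component spares us from inverting the normal form.

\begin{prop}\label{two}
Let $u,u'$ be finite energy solutions of \eqref{NLS} with $\cE(u(t)),\cE(u'(t))\le R^4$ at a time $t$. Let $\theta\in[0,1]$ and set, at that time,
\[
\mathcal D=N^{2-2s}\|\Psi_\theta(u)-\Psi_\theta(u')\|_2^2,\qquad
\Theta=1+\sup_KK^{-2}\|P_K(\Psi_\theta(u)-\Psi_\theta(u'))\|_\infty.
\]
Then $|\partial_\theta\mathcal D|\lessapprox\Theta^2N^{\frac83-s}R^4$. If $\theta=1$, then also $|\partial_t\mathcal D|\lessapprox\Theta^2N^{\frac83-s}R^4$.
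\end{prop}

Since $\Psi_\theta(u)$ involves finitely many Fourier modes of $u$, it is $C^1$ in time. A prime marks quantities built from $u'$. We use the notation
\[
d=u-u',\qquad b=\mathcal B(u)-\mathcal B(u'),\qquad B=N^{2-2s}A^2,
\]
\[
\beta_K=N^2\la K/N\ra^{-4},\qquad \lambda=\Theta N^{-4/3},\qquad \Lambda=\Theta N^{4-s}.
\]
The bound to be proved is $\Lambda\lambda R^4$. By hypothesis $\|u\|_4\le R$, and $u=\psi+V$ with
\begin{equation}\label{dec}
\|\psi_K\|_\infty\le R^{1/3}K^{-2/3},\qquad\|V\|_{H^1}\le R^2.
\end{equation}
In particular $\|u_K\|_2\lesssim R^2K^{-2/3}$. Bernstein's inequality gives $\|\ell_K\|_\infty\lesssim L_KR\lesssim K$. The same bounds hold for $u'$.

\subsection{Basic estimates}
\begin{lem}\label{diff}
For every $K\ge1$,
\begin{gather}
\beta_K\|d_K\|_\infty\lesssim\Lambda,\qquad \|Bd\|_\infty+\|B(d+2\theta b)\|_\infty\lessapprox\Lambda,\label{dinf}\\
\|d_K\|_2\lesssim\lambda R^2K^{2/3},\qquad\|d_K\|_4\lesssim\lambda K.\label{d24}
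\end{gather}
\end{lem}

\begin{proof}
We first claim that
\begin{equation}\label{dK}
\|d_K\|_\infty\lesssim\Theta N^{-s}K^2\la K/N\ra^2.
\end{equation}
If $2K\le N^2$, this follows from $d_K=N^{-s}(1+N^{-2}(1-\Delta))P_KAd$. Otherwise it follows from $\|d_K\|_\infty\lesssim KR$ and $R\le N^{4-s}\lesssim N^{-s-2}K^3$.

The first bound in \eqref{dinf} is a consequence of \eqref{dK}. The multiplier $A$, smoothly localized to $\la k\ra\sim K$, has a kernel of $L^1$ norm $O(N^s\la K/N\ra^{-2})$. Hence $\|P_KBd\|_\infty\lesssim\Lambda$, and likewise for $d+2\theta b$. Only $O(\log N)$ blocks are nonzero, which proves \eqref{dinf}.

For $K\le N$, \eqref{dK} gives $\|d_K\|_\infty\lesssim\Theta N^{-8/3}K^2\le\lambda K^{2/3}$, which implies \eqref{d24}. For $K>N$, the $L^2$ bound follows from $\|d_K\|_2\lesssim R^2K^{-2/3}$. For $K\ge N^{3/2}$, we have $\|d_K\|_4\lesssim R\le\lambda K$.

It remains to prove the $L^4$ bound for $N<K<N^{3/2}$. Write $d_K=d^1+d^2$ according to \eqref{dec}. Pointwise, $|d_K|^2\le|d^1|^2+2|d_K||d^2|$. Therefore
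\[
\|d_K\|_4^2\lesssim R^{2/3}K^{-4/3}+\Theta N^{-14/3}K^4\cdot R^2K^{-1}\lesssim K^2\big(N^{-29/9}+\Theta N^{-17/6}\big)\lesssim\lambda^2K^2.\qedhere
\]
\end{proof}

At a given scale $K$, we use the following terms:
\begin{itemize}
\item $g$ is \emph{bounded} if $\|g\|_4\lesssim R$;
\item $h$ is \emph{high} if $h=h_1+h_2$ with $\|h_1\|_\infty\lesssim RK^{-2/3}$ and $\|h_2\|_2\lesssim R^3K^{-1}$;
\item $e$ is \emph{small} if $\|e\|_2\lesssim\lambda R^2K^{2/3}$ and $\|e\|_4\lesssim\lambda K$.
\end{itemize}
These classes are stable under translation and conjugation. For such $g,h,e$,
\begin{equation}\label{product}
\|ghe\|_1\le\|g\|_2\|h_1\|_\infty\|e\|_2+\|g\|_4\|h_2\|_2\|e\|_4\lesssim\lambda R^4.
\end{equation}
The functions $u$ and $\ell_K$ are bounded. By \eqref{dec}, the functions
\[
u-\ell_K,\quad u_K,\quad K^{-1}\nabla\ell_K,\quad K^2q_K,\quad K\nabla q_K
\]
are both bounded and high. For the first one we use $L_K\sim K/R$, and the claim remains true when $L_K<1$. By \eqref{d24}, the functions
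\[
d_K,\quad\ell_K-\ell_K',\quad K^{-1}\nabla(\ell_K-\ell'_K),\quad K^2(q_K-q'_K),\quad K\nabla(q_K-q_K')
\]
are small.

\subsection{The cancellation}
Put $\rho_K=|\ell_K|^2+|\ell_K'|^2$. In the rest of this section, all dyadic sums are restricted to $K\le N^3$.

\begin{lem}\label{cancel}
We have $\|b\|_2\lessapprox\lambda R$ and
\[
\cL d=\sum_K\big(\rho_Kd_K+\ell_K\ell_K'\bar d_K\big)+r_1,\qquad \cL b=-\sum_K\ell_K\ell'_K\bar d_K+r_2,
\]
where $\|r_1\|_1+\|r_2\|_1\lessapprox\lambda R^4$.
\end{lem}

\begin{proof}
\emph{Step 1: the equation for $d$.} We have the identity
\[
\cL d=F(u)-F(u')=(|u|^2+|u'|^2)d+uu'\bar d.
\]
The blocks $d_K$ with $K>N^3$ contribute $O(R^4N^{-2})$ in $L^1$. For each remaining block, replace $u,u'$ by $\ell_K,\ell_K'$. The error is a sum of products of the form \eqref{product}. This proves the bound on $r_1$.

The $K$-th main term has frequencies $|k|\sim K$ and $L^{4/3}$ norm $O(\lambda R^2K)$. Applying Bernstein's inequality to $r_1$, we also obtain
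\begin{equation}\label{lowF}
\|P_{\le L}\cL d\|_{4/3}\lessapprox\lambda R^4L\qquad(L\ge1).
\end{equation}

\emph{Step 2: the equation for $b$.} Fix $K$ with $L=L_K\ge1$, and write $\ell=\ell_K$, $q=q_K$. Since $\cL\bar u=2\Delta\bar u-\overline{F(u)}$,
\[
\cL\big(\tfrac12\ell^2q\big)=-\ell^2\bar u_K+\mathrm I+\mathrm{II}+\mathrm{III},
\]
where
\[
\mathrm I=(\nabla\ell\cdot\nabla\ell)q+2\ell\,\nabla\ell\cdot\nabla q,\qquad
\mathrm{II}=-\tfrac12\ell^2(-\Delta)^{-1}P_K\overline{F(u)},\qquad
\mathrm{III}=\ell q\,P_{\le L}F(u).
\]
We subtract the same expression for $u'$. For the leading term,
\[
\ell^2\bar u_K-\ell'^2\bar u_K'=\ell\ell'\bar d_K+(\ell-\ell')(\ell\bar u_K+\ell'\bar u'_K),
\]
and \eqref{product} applies to the last term.

Each term of $\mathrm I$ is a product of three bounded factors, at least two of which are high. Hence $\mathrm I-\mathrm I'$ is a sum of products of the form \eqref{product}.

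For $\mathrm{II}$, we use $\|\ell^2-\ell'^2\|_4\lesssim\lambda K^2$, $\|\ell^2\|_4\lesssim KR$, $\|\ell^2\|_\infty\lesssim K^2$ and $\|F(u')\|_{4/3}\le R^3$. Together with Step 1, these give
\[
\|\mathrm{II}-\mathrm{II}'\|_1\lesssim K^{-2}\big(\lambda K^2\cdot R^3+KR\cdot\lambda R^2K+K^2\|r_1\|_1\big)\lessapprox\lambda R^4.
\]

For $\mathrm{III}$, note that $\|\ell-\ell'\|_4\lesssim\lambda L$, so $\|\ell-\ell'\|_\infty\lesssim\lambda L^2$. Thus
\[
\|\ell q\|_4\lesssim R/K,\qquad\|\ell q-\ell'q'\|_4\lesssim K\cdot\lambda K^{-1}+\lambda L^2\cdot RK^{-2}\lesssim\lambda.
\]
By \eqref{lowF},
\[
\|\mathrm{III}-\mathrm{III}'\|_1\lessapprox\lambda R^3+(R/K)\,\lambda R^4L\lesssim\lambda R^4.
\]

Finally, $\ell^2q-\ell'^2q'=\ell(\ell q-\ell'q')+(\ell-\ell')\ell'q'$ has $L^2$ norm $O(\lambda R)$. Summing over the $O(\log N)$ values of $K$ completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{two}}
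We have
\[
\mathcal D=\tfrac12\la Bd,d\ra+\tfrac12\la B(d+2\theta b),d+2\theta b\ra.
\]
Hence $|\partial_\theta\mathcal D|\lesssim\|B(d+2\theta b)\|_\infty\|b\|_2\lessapprox\Lambda\lambda R$.

Now let $\theta=1$. Then \eqref{dinf} gives $\|Bd\|_\infty+\|Bb\|_\infty\lessapprox\Lambda$. Since $B$ commutes with $\Delta$,
\[
\tfrac12\partial_t\mathcal D=\Im\la\cL d+\cL b,Bd\ra+\Im\la\cL d+2\cL b,Bb\ra.
\]
Insert Lemma \ref{cancel}. The contributions of $r_1$ and $r_2$ are $\lessapprox\Lambda\lambda R^4$. What remains is $\Sigma_1+\Sigma_2$, where
\[
\Sigma_1=\sum_K\Im\la\rho_Kd_K,Bd\ra,\qquad\Sigma_2=\sum_K\Im\la\rho_Kd_K-\ell_K\ell_K'\bar d_K,Bb\ra.
\]
By frequency localization, the $K$-th term of $\Sigma_2$ is $O(\beta_KR^2\|d_K\|_\infty\|b\|_2)$. Thus $|\Sigma_2|\lessapprox\Lambda\lambda R^3$.

In $\Sigma_1$ we use that $\rho_K$ is real. Expand $Bd=\sum_{K'\le N^3}Bd_{K'}$; only $K'\sim K$ contributes. Symmetrizing in $K$ and $K'$ gives
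\[
2\Sigma_1=\sum_{K\sim K'}\Im\big\la[B,\rho_K]d_K+(\rho_K-\rho_{K'})Bd_K,\ d_{K'}\big\ra.
\]
Here $B$ may be smoothly localized to $\la k\ra\sim K$. It is then the convolution with a kernel $\kappa$ satisfying $\int_{\R^4}(1+K|y|)|\kappa(y)|\,dy\lesssim\beta_K$. Therefore $\beta_K^{-1}Bd_K$ is small, and
\[
[B,\rho_K]d_K(x)=-\int_{\R^4}\int_0^1\kappa(y)\,y\cdot\nabla\rho_K(x-ry)\,d_K(x-y)\,dr\,dy.
\]
Both $K^{-1}\nabla\rho_K$ and $\rho_K-\rho_{K'}$ are sums of products of a bounded and a high function. By \eqref{product}, the first entry of each inner product has $L^1$ norm $O(\beta_K\lambda R^4)$. Since $\beta_K\|d_{K'}\|_\infty\lesssim\Lambda$, we conclude that $|\Sigma_1|\lessapprox\Lambda\lambda R^4$.\qed

\section{Modified energy estimate II: Loss of information}\label{sec:loss}

\begin{proof}[Proof of Proposition \ref{loss}]
Write $u=u_n$. Let $R$ be the least dyadic number with $\cE_*\le R^4$, so that $R^4\le16\cE_*$. Let $\tilde t=N^{-10}\lfloor N^{10}t_*\rfloor$. Define the label
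\[
\mathsf J=(R,\tilde t)\quad\text{if }R\le N^{1/6},\qquad\mathsf J=\infty\quad\text{otherwise}.
\]
Let $p_j=\mathbb P(\mathsf J=j)$. A superscript $j$ means that information is computed under $\mathbb P(\,\cdot\,|\,\mathsf J=j)$. The label takes $O(TN^{11})$ values, so Lemma \ref{info}(a) gives
\begin{equation}\label{split}
\cI_N(u(0))-\cI_N(u(t_*))\le C\log(TN)+\sum_jp_j\big(\cI^j_N(u(0))-\cI_N^j(u(t_*))\big).
\end{equation}
After multiplication by $N^{2-2s}$, the logarithmic term is acceptable, since $\cE_*\ge1$.

\smallskip
\noindent$\bullet$ \textbf{Case 1: $j=(R,\tilde t)$.} Under the conditional law, $R$ and $\tilde t$ are deterministic and $\cE(u(t))\le R^4$ on $[0,T]$. The vector $\Psi_0(u)$ is an isometric image of $A_Nu$. We join $\Psi_0(u(0))$ to $\Psi_0(u(\tilde t))$ by the three paths
\[
\theta\mapsto\Psi_\theta(u(0)),\qquad t\mapsto\Psi_1(u(t)),\qquad\theta\mapsto\Psi_{1-\theta}(u(\tilde t)).
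\]
Lemma \ref{info}(c) applies at each point of these paths. It gives two solutions $u,u'$, each with the conditional law, such that $N^{2-2s}$ times the derivative of the information is $\pm\frac12\E\,\partial_\theta\mathcal D$ or $\frac12\E\,\partial_t\mathcal D$.

Moreover, $\Psi_\theta(u)-\Psi_\theta(u')$ is a difference of two standard Gaussian vectors with frequencies $|k|\le2N^2$. The argument for \eqref{sup} therefore gives $\E\Theta^2\lessapprox1$. By Proposition \ref{two},
\[
N^{2-2s}\big|\cI_N^j(u(0))-\cI_N^j(u(\tilde t))\big|\lessapprox TN^{\frac83-s}R^4.
\]
Next, $\|A_N\partial_tu\|_2\le N^{s+2}\|\partial_tu\|_{H^{-2}}\lesssim N^5R^3\le N^6$. The dimension is $O(N^8)$, so Lemma \ref{info}(d) gives $|\cI_N^j(u(t_*))-\cI_N^j(u(\tilde t))|\lesssim1$. Since $R^4\le16\min(\cE_*,N^{2/3})$, the sum over these labels obeys the required bound.

\smallskip
\noindent$\bullet$ \textbf{Case 2: $j=\infty$.} We discard $\cI_N^j(u(t_*))\ge0$. Put $a_k=\gamma_{n,k}A_N(k)^2$. Then
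\[
\sum_k\log(1+a_k)\le\sum_k\log\big(1+N^{2s}\la k\ra^{-2s}\big)\lesssim N^4.
\]
Relative entropy is nonnegative and $a/(1+a)\le\log(1+a)$. So Lemma \ref{info}(b) gives
\[
\cI_N^j(u(0))=\cI_N^j(\phi_n)\le\sum_k\log(1+a_k)\big(1+\E[\,|g_k|^2\,|\,\mathsf J=\infty]\big).
\]
Also $\E[|g_k|^2\mathbf 1_{\mathsf J=\infty}]\le p_\infty\log N+\E(|g_k|^2-\log N)_+=p_\infty\log N+N^{-1}$. Hence
\[
N^{2-2s}p_\infty\cI_N^j(u(0))\lessapprox N^{6-2s}(p_\infty+N^{-1})\le N^{\frac83-s}\big(N^{2/3}p_\infty+1\big).
\]
On $\{\mathsf J=\infty\}$ we have $16\cE_*\ge N^{2/3}$. Thus $N^{2/3}p_\infty\le16\,\E\min(\cE_*,N^{2/3})$, which completes the proof.
\end{proof}

\section{Perturbation of the critical theory}\label{sec:local}

\subsection{Function spaces}
We use the spaces $X^r,Y^r$ of \cite{HTT1}. Their norms are the $\ell^2_k$ norms of $\la k\ra^r\|e^{it|k|^2}\widehat u(t,k)\|$, with the inner norm taken in $U^2$ and $V^2$ respectively. One has $X^r\subset Y^r\subset V^2_\Delta H^r$. In this section $I=[t_0,t_1]$ has length at most $1$. Put
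\[
\|G\|_{\mathcal N(I)}=\Big\|\int_{t_0}^te^{i(t-t')\Delta}G(t')\,dt'\Big\|_{X^1(I)},\qquad
\|w\|_{S(I)}^4=\sum_KK^2\|w_K\|_{L^4(I\times\T^4)}^4.
\]
We quote four facts.
\begin{itemize}
\item[(F1)] \cite[Proposition 2.11]{HTT1} If $G\in L^1(I;H^1)$, then $\|G\|_{\mathcal N(I)}\lesssim\sup|\int_I\la G,v\ra\,dt|$, where the supremum is over $\|v\|_{Y^{-1}}\le1$.
\item[(F2)] \cite{BD,KV} If $p>3$ and $C$ is a frequency cube of side $J\ge1$, then $\|P_Cv\|_{L^p(I\times\T^4)}\lesssim J^{2-6/p}\|P_Cv\|_{Y^0}$. In particular $\|w\|_{S(I)}\lesssim\|w\|_{X^1(I)}$.
\item[(F3)] \cite[Section 4]{Y1} For some $\nu\in(0,1)$,
\[
\|w_1\bar w_2w_3\|_{\mathcal N(I)}\lesssim\sum_i\|w_i\|_{X^1(I)}\prod_{j\ne i}\|w_j\|_{S(I)}^\nu\|w_j\|_{X^1(I)}^{1-\nu}.
\]
\item[(F4)] \cite[Proposition 2.20]{HHK} A linear map with norm at most $a$ on $U^2$ and at most $a'\ge a$ on $U^4$ has norm $O(a(1+\log(a'/a)))$ on $V^2_{-,rc}$.
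\end{itemize}

Let $\|z\|_{\mathcal Z(I)}$ be the least $C$ such that, for all $K$ and all $v\in Y^0$,
\[
\|z_K\|_{L^\infty_{t,x}}\le CK^{-2/3},\qquad\mathcal Q_K(z_K,v)\le CK^{-9/8}\|v\|_{Y^0},
\]
with time restricted to $I$. For a bounded scalar function $a(t)$ we have
\begin{equation}\label{ZZ}
\|a(t)e^{it\Delta}\psi\|_{\mathcal Z(I)}\lesssim\|a\|_{L^\infty}\|\psi\|_Z.
\end{equation}
Indeed, the bound $K^{-7/6}$ for free waves $v$ extends to $U^2_\Delta L^2$ by summing over the steps of an atom. H\"older's inequality gives the bound $K^{-2/3}$ on $U^4_\Delta L^2\subset L^\infty_tL^2_x$. Now apply (F4).

\subsection{The nonlinear estimate}
Let $u$ solve \eqref{NLS} with constant mass $m$, and let $z=e^{i(t-t_0)(\Delta-2m)}\psi$. The phase is the usual gauge of \cite{Bo}. Then $w=u-z$ solves
\begin{equation}\label{weq}
\cL w=F(w)+\mathcal G(z,w),\qquad\mathcal G(z,w)=F(z+w)-F(w)-2\|z+w\|_2^2\,z.
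\end{equation}
The term $\mathcal G(z,w)$ is the sum, over $(u_1,u_2,u_3)\in\{z,w\}^3\setminus\{(w,w,w)\}$, of
\[
\mathcal T(u_1,u_2,u_3)=u_1\bar u_2u_3-\epsilon_1u_1\int\bar u_2u_3-\epsilon_3u_3\int u_1\bar u_2.
\]
Here $\epsilon_j=1$ if $u_j$ is \emph{rough} (a factor $z$), and $\epsilon_j=0$ if $u_j$ is \emph{regular} (a factor $w$).

\begin{lem}\label{tri}
Measure rough factors in $\mathcal Z(I)$ and regular factors in $X^1(I)$. If at least one factor is rough, then $\|\mathcal T(u_1,u_2,u_3)\|_{\mathcal N(I)}\lesssim|I|^{1/24}\prod_j\|u_j\|$.
\end{lem}

\begin{proof}
Normalize $\|u_j\|=1$ and take $\|v\|_{Y^{-1}}\le1$. Lebesgue norms in this proof are over $I\times\T^4$. Factors of both types satisfy
\begin{equation}\label{L3}
\|P_Ku_j\|_{L^3}\lesssim|I|^{1/24}K^{-2/3},\qquad\|P_Ku_j\|_{L^6}\lesssim1.
\end{equation}
This is clear for rough factors. For regular factors, (F2) gives the $L^6$ bound and also $\|P_Ku_j\|_{L^3}\lesssim\min(K^{-8/9},|I|^{1/6})$.

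Decompose the three factors dyadically. Let $K$ and $J$ be the largest and the second largest frequency. In $\int_I\la\mathcal T,v\ra$ we may replace $v$ by $P_{\le16K}v$, whose $Y^0$ norm is $O(K)$. The two terms of $\mathcal T$ that contain an integral are averages of products in which two factors have been translated. So in Cases 1 and 3 it suffices to treat $u_1\bar u_2u_3$.

\smallskip
\noindent$\bullet$ \textbf{Case 1: the top factor is rough and $J>K^{3/4}/8$.} Put the top factor in $L^\infty$ and the other three functions in $L^3$. By (F2) and \eqref{L3}, the contribution is
\[
\lesssim K^{1+\varepsilon}K^{-2/3}J^{-2/3}|I|^{1/24}\lesssim K^{-1/8}|I|^{1/24}.
\]

\smallskip
\noindent$\bullet$ \textbf{Case 2: the top factor is rough and $J\le K^{3/4}/8$.} Call the top factor $z_K$. Any spatial integral in $\mathcal T$ that contains it vanishes. If it is in the first position, then $\mathcal T=z_K\Pi_K^0(\bar u_2u_3)$, and the third position is symmetric. If it is in the second position, then $\mathcal T=\bar z_K\Pi_K(u_1u_3)$. By \eqref{L3}, the product of the two lower factors is $O(|I|^{1/24})$ in $L^2$. The contribution is therefore
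\[
\lesssim\mathcal Q_K(z_K,P_{\le16K}v)\,|I|^{1/24}\lesssim K^{-1/8}|I|^{1/24}.
\]

\smallskip
\noindent$\bullet$ \textbf{Case 3: the top factor $w_K$ is regular.} One of the two lower factors is rough. Putting it in $L^\infty$ shows that their product is $O(J^{-2/3}|I|^{1/24})$ in $L^3$. Split $w_K$ and each $v_{K_0}$, $K_0\lesssim K$, into frequency cubes of side $J$. Each cube interacts with $O(1)$ others. By (F2) and the Cauchy--Schwarz inequality, the contribution is
\[
\lesssim|I|^{1/24}J^{\varepsilon-2/3}\,\frac{K_0}{K}\,\|w_K\|_{Y^1}\|v_{K_0}\|_{Y^{-1}}.
\]

All three bounds are summable, the last one by Schur's test. The sums over $K\ge K_1$ tend to zero as $K_1\to\infty$, uniformly in $v$. We may thus apply (F1) to $P_{\le K_1}\mathcal T$ and pass to the limit.
\end{proof}

\subsection{Stability}
\begin{lem}\label{stable}
Let $(z,w)$ and $(\tilde z,\tilde w)$ in $\mathcal Z(I)\times X^1(I)$ solve \eqref{weq}. Suppose that $z$, $\tilde z$ and $\tilde w$ have norms at most $\Gamma$, and put
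\[
\varrho=\|w(t_0)-\tilde w(t_0)\|_{H^1}+|I|^{1/24}\|z-\tilde z\|_{\mathcal Z(I)}.
\]
Then $\|w-\tilde w\|_{X^1(I)}\le C(\Gamma)\varrho$ under either of the following assumptions:
\begin{itemize}
\item[(i)] $\|w\|_{X^1(I)}\le\Gamma$;
\item[(ii)] $\varrho\le\varrho_0(\Gamma)$, for a suitable $\varrho_0(\Gamma)>0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The quantity $\|\cdot\|_S^4$ is additive in the interval. So we can split $I$ into $O_{\Gamma,\varepsilon}(1)$ intervals $I'$ with $|I'|+\|w\|_{S(I')}+\|\tilde w\|_{S(I')}\le\varepsilon$. By (F3) and Lemma \ref{tri},
\[
\|\cL(w-\tilde w)\|_{\mathcal N(I')}\lesssim_\Gamma(\varepsilon^\nu+\varepsilon^{1/24})\|w-\tilde w\|_{X^1(I')}+\varrho.
\]
Choose $\varepsilon=\varepsilon(\Gamma)$ small, absorb the first term, and iterate over the intervals.

(ii) By (F3) and Lemma \ref{tri}, there is $h>0$, depending on $w$, such that $\|\cL w\|_{\mathcal N(I')}\le1$ whenever $|I'|\le h$. Suppose that $t=t_0$, or that $\|w\|_{X^1([t_0,t])}\le\Gamma+1$. Then the norm of $w$ on $[t_0,t+h]\cap I$ is at most $C(\Gamma+2)$, with $C$ absolute. If $\varrho_0(\Gamma)$ is small, part (i) improves this to $\Gamma+1$. By induction $\|w\|_{X^1(I)}\le\Gamma+1$, and (i) applies.
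\end{proof}

\begin{cor}\label{local}
For every $\Gamma$ there are $\tau(\Gamma)>0$ and $C(\Gamma)$ with the following property. Let $u$ be a finite energy solution of mass $m$, and let $u(t_0)=\psi+V$ with $\|\psi\|_Z,\|V\|_{H^1}\le\Gamma$. Then
\[
\|u-e^{i(t-t_0)(\Delta-2m)}\psi\|_{X^1([t_0,t_0+\tau(\Gamma)])}\le C(\Gamma).
\]
\end{cor}

\begin{proof}
Since $\psi\in H^1$, the function to be estimated lies in $X^1$. It solves \eqref{weq}. Apply Lemma \ref{stable}(ii) with $\tilde z=0$ and with $\tilde w$ the solution of \eqref{NLS} such that $\tilde w(t_0)=V$. Theorem \ref{Yue} bounds $\tilde w$, and $\varrho\lesssim\tau^{1/24}\Gamma$ by \eqref{ZZ}.
\end{proof}

\section{On the global well-posedness}

The time $\tau(\Gamma)$ is not quantitative, so bounds at fixed times would not suffice to iterate Corollary \ref{local}. This is why the supremum in Corollary \ref{apriori} is inside the expectation.

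\begin{proof}[Proof of Theorem \ref{main}]
By the symmetry $u(t)\mapsto\bar u(-t)$, it suffices to work on $[0,T]$ with $T$ an integer. Restrict $n$ to a sequence along which $\phi_n\to\phi$ in $Z$ almost surely.

\emph{Existence.} By Corollary \ref{apriori} and Fatou's lemma, for almost every $\phi$ there are $\Gamma<\infty$ and a further subsequence along which
\[
\sup_{[0,T]}\cE(u_n(t))\le\Gamma,\qquad\|\phi_n\|_Z\le\Gamma.
\]
Let $m_n=M[u_n]$, $z_n=e^{it(\Delta-2m_n)}\phi_n$ and $w_n=u_n-z_n$. For $t_0\in[0,T]$ and $0\le t-t_0\le\tau(\Gamma)$, Corollary \ref{local} gives
\[
\|u_n(t)-e^{i(t-t_0)(\Delta-2m_n)}u_n(t_0)\|_{H^1}\le C(\Gamma).
\]
The group $e^{it(\Delta-2m_n)}$ is unitary on $H^1$. Adding these increments shows that $w_n$ is bounded in $L^\infty([0,T];H^1)$. Now apply Corollary \ref{local} again, to the decomposition $u_n(t_0)=z_n(t_0)+w_n(t_0)$. It shows that $w_n$ is bounded in $X^1([0,T])$.

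We have $m_n\to m$. By \eqref{ZZ}, $z_n$ converges to $z=e^{it(\Delta-2m)}\phi$ in $\mathcal Z(I)$ on each unit interval. By Lemma \ref{stable}(i), $w_n$ converges in $X^1([0,T])$ to some $w$. Hence $u_n\to u=z+w$ in $C([0,T];L^4)$, and $u$ solves \eqref{NLS}.

\emph{Uniqueness.} A solution of the form \eqref{structure} belongs to $C_tL^4$. It conserves the mass, because
\[
\partial_t\|P_{\le K}u\|_2^2=2\Im\la F(u),P_{\le K}^2u\ra
\]
is bounded and tends to zero as $K\to\infty$. So its regular part solves \eqref{weq}, and Lemma \ref{stable}(i) gives uniqueness. In particular $u$ depends neither on $T$ nor on $\sigma_0$.

\emph{Convergence.} Let $f^j\to f$ in $H^1$, and let $\psi^j\in H^1\cap Z$ converge to $\phi$ in $Z$. Apply Lemma \ref{stable}(ii) on successive unit intervals, with $(z,w)$ as the reference pair. It shows that the solutions with data $f^j+\psi^j$ converge to $u$ in $Z+H^1$, uniformly on $[0,T]$. This covers the truncated data $\pi_ju_0$, by the remark after Lemma \ref{gauss}.

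It also covers the whole sequence $u_n$. Fatou's lemma and Corollary \ref{apriori} then give $\E\sup_{[0,T]}\cE(u(t))\lesssim T^{C_0}$. Choosing $\sigma_0>\sigma$ yields \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
For fixed $N$ and $t$, both $A_Nu_n(t)\to A_Nu(t)$ and $A_N\phi_n\to A_N\phi$ hold almost surely. Relative entropy is jointly lower semicontinuous under weak convergence. The theorem follows from Fatou's lemma in $N$ and the bound on $\mathcal F_n(u_n(t))$ in Corollary \ref{apriori}.
\end{proof}

\appendix
\section{Information in a Gaussian channel}\label{app}

Let $W$ be a square integrable random vector in $\mathbb C^D$, defined on $(\Omega,\mathbb P)$. Let $\xi$ be an independent standard Gaussian vector, with density $\mathsf g(x)=\pi^{-D}e^{-|x|^2}$. Writing $\mathsf h$ for differential entropy, the mutual information between $W$ and $W+\xi$ is
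\[
\cI(W)=\mathsf h(W+\xi)-\mathsf h(\xi).
\]
In the text, $\cI_N(U)=\cI(A_NU)$.

\begin{lem}\label{info}
\textup{(a)} The quantity $\cI$ is nonnegative, and is unchanged by translations and by linear isometric embeddings. Let $\mathsf J$ be a random variable on $\Omega$ taking $M$ values with probabilities $p_j$. Let $\cI^j$ be computed conditionally on $\mathsf J=j$. Then
\[
\cI(W)-\log M\le\sum_jp_j\cI^j(W)\le\cI(W).
\]

\textup{(b)} If $G=(\sqrt{a_k}\,g_k)_k$, then $\cI(G)=\sum_k\log(1+a_k)$ and
\[
\Ent(W+\xi\,|\,G+\xi)=\sum_k\frac{\E|W_k|^2-a_k}{1+a_k}+\cI(G)-\cI(W).
\]

\textup{(c)} Let $W_r(\omega)$ be $C^1$ in $r$, with $W_r$ and $\partial_rW_r$ uniformly bounded. Then $\cI(W_r)$ is $C^1$. For each $r_0$ there is a random pair $(\omega,\omega')$, each component having law $\mathbb P$, such that
\[
\partial_r\cI(W_r)\big|_{r=r_0}=\tfrac12\,\E\,\partial_r|W_r(\omega)-W_r(\omega')|^2\big|_{r=r_0}.
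\]
Moreover, $W_{r_0}(\omega)-W_{r_0}(\omega')$ is the difference of two standard Gaussian vectors, not necessarily independent.

\textup{(d)} For bounded $W$ and $\widetilde W$, we have $|\cI(W)-\cI(\widetilde W)|\le4\sqrt D\,\sup|W-\widetilde W|$.
\end{lem}

\begin{proof}
Put $X=W+\xi$.

(a) Nonnegativity follows from $\mathsf h(X)\ge\mathsf h(X|W)=\mathsf h(\xi)$. The invariances follow from the translation invariance of $\mathsf h$, and from the unitary invariance and product structure of $\mathsf g$. The last assertion is the standard inequality $0\le\mathsf h(X)-\mathsf h(X|\mathsf J)\le\log M$.

(b) The formula for $\cI(G)$ is the entropy of a Gaussian vector. The relative entropy equals
\[
-\mathsf h(X)+\sum_k\Big(\log\big(\pi(1+a_k)\big)+\frac{\E|W_k|^2+1}{1+a_k}\Big),
\]
and $\mathsf h(\xi)=D(1+\log\pi)$.

(c) The density of $W_r+\xi$ is $p_r(x)=\E\,\mathsf g(x-W_r)$. At $r=r_0$, give $(\omega,\omega',X)$ the law
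\[
\frac{\mathsf g(x-W(\omega))\,\mathsf g(x-W(\omega'))}{p(x)}\,\mathbb P(d\omega)\,\mathbb P(d\omega')\,dx.
\]
Write $W'=W(\omega')$. This law is symmetric in $\omega$ and $\omega'$, and these variables are conditionally independent given $X$. Integrating out $\omega'$ shows that $\omega$ has law $\mathbb P$, and that $\xi=X-W$ is standard Gaussian and independent of $\omega$. By symmetry $\xi'=X-W'$ is standard Gaussian, and $W-W'=\xi'-\xi$.

Identify $\mathbb C^D$ with $\R^{2D}$ and write $\dot W=\partial_rW$. Then
\[
\partial_rp=-\operatorname{div}\E[\dot W\mathsf g(x-W)],\qquad\nabla\log p(X)=-2\,\E[X-W'\,|\,X].
\]
The functions $p$ and $\partial_rp$ have Gaussian decay, and $\log p$ grows at most quadratically. We may therefore differentiate under the integral and integrate by parts:
\[
\partial_r\mathsf h(X)=-\E[\dot W\cdot\nabla\log p(X)]=2\,\E[\dot W\cdot(X-W')]=2\,\E[\dot W\cdot(W-W')].
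\]
The last step uses that $\xi$ is centered and independent of $\omega$. By symmetry, the result equals $\E[(\dot W-\dot W')\cdot(W-W')]$.

(d) Apply (c) to the segment from $W$ to $\widetilde W$, and use $\E|\xi-\xi'|\le2\sqrt D$.
\end{proof}

\end{document}
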